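# The Lê–Ramanujam theorem on arbitrary complex spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a holomorphic family of functions with isolated critical points on an arbitrary Whitney stratified complex space is topologically trivial if and only if the critical point does not split. There is no restriction on the dimension, on the singularities of the space, or on the dependence on the parameters. The main step is an equisingularity criterion for families of normal surface singularities with a boundary curve. It also shows that μ-constant families of two-dimensional isolated complete intersection singularities are topologically trivial.

## 1. Introduction

Let $(X,0)\subset(\mathbb C^n,0)$ be a reduced analytic germ, with a complex analytic Whitney stratification in which $\{0\}$ is a stratum. A point is *critical* for a function if the restriction of the function to the stratum of that point is not a submersion there. Let
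$$f_t:(X,0)\to(\mathbb C,0),\qquad t\in(\mathbb C^m,0),$$
be a holomorphic family such that $f_0$ has an isolated critical point. The Lê–Ramanujam problem asks whether the family is topologically trivial when this critical point does not split.

### Known results

For $X=\mathbb C^n$, non-splitting means that the Milnor number is constant. The answer is positive for $n\ne3$, by Lê–Ramanujam [LR], Timourian [Ti] and King [Ki]. Parusiński [Pa] proved it for linear families $f_0+t\varphi$ and all $n$. As reported in [GLM], a 2026 manuscript of OpenAI claims the remaining case $X=\mathbb C^3$.

Parameswaran [Pm] treated isolated complete intersection singularities (ICIS) of dimension different from two. Related results for isolated singular spaces [JT] and determinantal singularities [NOT] have the same gap in dimension. For Gorenstein surfaces, Laufer [La] and Okuma [Ok] obtain simultaneous resolutions from the constancy of invariants of the resolution graph. They do not assume only that μ is constant.

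For general $X$, the best result I know is due to Giménez Conejero, Lind and Menegon [GLM], following work of Menegon and collaborators on the abstract topological type. They prove embedded triviality for non-splitting families $f_0+\rho(t)\varphi$, provided that $\varphi$ has an isolated critical point on $f_0^{-1}(0)$.

### New results

Extend $f$ holomorphically to $\mathbb C^n$. For a stratum $S\ne\{0\}$, let $\mu_S(f)$ be the intersection number, over $0$, of the graph of $df$ with the closure of the conormal bundle of $S$. It counts the critical points on $S$ of a Morsification. For $X=\mathbb C^n$ it is the Milnor number. For an ICIS $X$ it differs from the Milnor number of $f^{-1}(0)$ by a constant.

**Theorem A.** *For every $X$ and every family $f_t$ as above, the following are equivalent.*

1. *There is a neighbourhood of $0$ in which $0$ is the only critical point of $f_t$, for all small $t$.*
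2. *All the numbers $\mu_S(f_t)$ are independent of $t$.*
3. *There is a germ of homeomorphism $(x,t)\mapsto(h_t(x),t)$ of $X\times\mathbb C^m$ such that $h_0=\mathrm{id}$, each $h_t$ preserves the strata, and $f_t\circ h_t=f_0$.*

In the second theorem the space itself varies. Fibres are taken in a fixed Milnor ball, and smooth points count as quotient singularities.

**Theorem B.** *Let $X_t\subset\mathbb C^n$ be a flat one-parameter deformation of a normal surface singularity $(X_0,0)$, with $0\in X_t$ and $X_t\setminus0$ smooth. The following are equivalent.*

1. *For small $t\neq0$, the fibre $X_t$ has the integral homology of a point.*
2. *After a finite base change, the family has a simultaneous resolution whose exceptional divisor has relative normal crossings.*
3. *The family of germs $(\mathbb C^n,X_t,0)$ is topologically trivial.*

*If $(X_t,0)$ is not a quotient singularity for $t\neq0$, these conditions are also equivalent to $\chi(X_t)=1$.*

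No Gorenstein or $\mathbb Q$-Gorenstein hypothesis is made. The exception in the last sentence is necessary: the singularity $\frac14(1,1)$ has a smoothing with $\chi(X_t)=1$.

**Corollary C.** *Every μ-constant one-parameter family of two-dimensional ICIS is topologically trivial, as an embedded family, and has constant resolution graph.*

Theorem A contains the case $X=\mathbb C^3$, for which I claim no priority. I have not seen the OpenAI manuscript and do not use it. Its methods may overlap with those of Section 3.

### Method

Section 2 reduces topological triviality to a condition on each stratum of a single zero set. It uses Stallings' engulfing and a shrinking argument in the style of M. Brown. Strata of the zero set of complex dimension at least three are then handled by the local Lefschetz theorem.

For strata of complex dimension two, engulfing is unavailable. In Section 3 we study a semistable minimal model instead. The logarithmic Bogomolov–Miyaoka–Yau inequality forces its compact components to have volume zero, which allows us to contract them. The use of threefold minimal models in such problems goes back to Kollár–Shepherd-Barron [KSB], and the role of the logarithmic volume to Wahl and Okuma [Ok].

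We use Thom–Mather theory, local conic structure and Verdier's rugose vector fields [Ve] freely.

## 2. From fibres to families

Let $\mathcal X\subset\mathbb C^n\times\mathbb C^m$ be an analytic germ containing $\Sigma=\{0\}\times\mathbb C^m$, with coordinates $(x,t)$. Let $F:\mathcal X\to\mathbb C^k$, with $k\in\{0,1\}$, be holomorphic and vanish on $\Sigma$. Suppose that $\mathcal X\setminus\Sigma$ is Whitney stratified by differences of analytic germs, and that $(F,t)$ is a submersion on every stratum.

Choose a small $\varepsilon>0$, then a small $\eta>0$ and a small closed cube $D\subset\mathbb C^m$ centred at $0$. Put
$$T=\mathcal X\cap\{|x|\le\varepsilon,\ |F|\le\eta,\ t\in D\},\qquad \mathcal N=(T\cap\{F=0\})\setminus\Sigma .$$
We make these choices so that $(F,t,|x|)$ is a stratified submersion at the points of $T$ with $|x|\ge\varepsilon/2$. Write $T_t$ and $N_t$ for the fibres, and $\partial N_t=N_t\cap\{|x|=\varepsilon\}$.

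For fixed $t$, take $\varepsilon'\ll\varepsilon$ within the range of the conic structure of $N_t$. Set
$$W=N_t\cap\{|x|\ge\varepsilon'\},\qquad \partial_+W=\partial N_t,\qquad \partial_-W=N_t\cap\{|x|=\varepsilon'\}.$$

A *move* of $N_t$ is a stratum-preserving isotopy, starting at the identity, with compact support disjoint from $\partial N_t$. We use the same word for its final map. Moves of $\mathcal N$ are defined in the same way and must preserve $t$. We call $N_t$ *engulfable* if every compact subset can be moved into every neighbourhood of $\partial N_t$.

**Proposition 2.1.** *If $N_t$ is engulfable for every $t\in D$, there is a homeomorphism $T_0\times D\to T$ which preserves $t$, $F$, $\Sigma$ and the strata, and is the identity over $t=0$.*

*Proof.* Put $K=T\cap\{F=0,\ |x|\le\varepsilon/2\}$.

*Step 1: the complement of $K$ is trivial.* Lift the real coordinate vector fields of $D$ to rugose stratified fields on $T\setminus\Sigma$ which annihilate $F$, and which annihilate $|x|$ where $|x|\ge\varepsilon/2$. A trajectory in $T\setminus K$ stays in a compact subset of $T\setminus K$, because either a value $F\ne0$ or a value $|x|>\varepsilon/2$ is preserved along it. The flows therefore trivialize $T\setminus K$ over $D$, preserving $F$ and the strata.

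*Step 2: engulfing with parameters.* Let $Q\subset\mathcal N$ be compact, let $A\subset D$ be a compact polyhedron, and let $\varepsilon/2<a<b<\varepsilon$. We claim that some move of $\mathcal N$, supported in $\{|x|<b\}$, takes the part of $Q$ over $A$ into $\{|x|>a\}$.

We use induction on $\dim A$, starting with $A=\emptyset$. Choose $c\in(a,b)$. The space $N_t\cap\{|x|\le b\}$ is stratified homeomorphic to $N_t$. So for each $t$ there is a move supported in $\{|x|<b\}$ taking $Q_t$ into $\{|x|>c\}$. A stratified submersion is a product near a compact subset of a fibre. Hence this move extends, with the same properties, over a neighbourhood of $t$.

Triangulate $A$ so finely that there is such an isotopy $g^\tau_s$, $0\le s\le1$, over a neighbourhood of each simplex $\tau$ of top dimension. Let $Q'$ be the union of $Q$ and all the sets $g^\tau_s(Q|_\tau)$. It is compact.

By induction, some move $g'$ supported in $\{|x|<c\}$ takes $Q'$ into $\{|x|>a\}$ over the codimension one skeleton of $A$. It then does so over an open neighbourhood $O$ of that skeleton.

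Choose cut-off functions $\beta_\tau:D\to[0,1]$ equal to $1$ on $\tau\setminus O$, with small disjoint supports that meet $A$ only in $\tau$. The maps $g^\tau_{\beta_\tau(t)}$ define a move $g$. Over $A\cap O$ we have $g(Q)\subset Q'$. Over $A\setminus O$ we have $g(Q)\subset\{|x|>c\}$, which $g'$ fixes. Thus $g'g$ proves the claim.

*Step 3: shrinking $K$.* Let $\mathcal U$ be a neighbourhood of $K$ and $\mathcal O$ an open neighbourhood of $\Sigma$ in $T$. Apply Step 2 with $A=D$, $Q=\mathcal N\setminus\mathcal O$ and $b$ close to $\varepsilon/2$. The inverse move is supported in $\mathcal U$ and takes $K\setminus\Sigma$ into $\mathcal O$.

Near its support, $T$ is the product of $\mathcal N$ and a disc with coordinate $F$. Damping the isotopy as $|F|$ grows gives a homeomorphism $h$ of $T$. It is supported in $\mathcal U\setminus\Sigma$, preserves $F$, $t$ and the strata, and satisfies $h(K)\subset\mathcal O$.

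Choose inductively such maps $h_j$, supported in nested neighbourhoods $\mathcal U_j$ with $\bigcap\overline{\mathcal U_j}=K$, so that $G_j=h_1\circ\cdots\circ h_j$ satisfies
$$G_j(\mathcal U_{j+1})\subset\{|x|<1/j\}.$$
On $T\setminus K$ the sequence $G_j$ is locally eventually constant. Its limit is an injective local homeomorphism into $T\setminus\Sigma$. It is onto, since a point with $|x|\ge1/j$ equals $G_j(y)$ for some $y\notin\mathcal U_{j+1}$.

By Step 1 we obtain a trivialization $(T_0\setminus0)\times D\to T\setminus\Sigma$, which we normalize to be the identity over $0$. It is proper and preserves $t$, so it extends to a homeomorphism across $\Sigma$. ∎

Fix $t$ and write $N=N_t$. Let $M$ be a stratum of $N$, including its points on $\partial N$, and let $\overline M$ be its closure in $N$. We distinguish two types of strata.

* **Type I.** There are a closed smooth manifold $L$, a closed submanifold $\ell$ (possibly empty), and a proper map $\nu:L\times[0,\infty)\to\overline M$. They satisfy $\nu^{-1}(\partial N)=L\times0$ and $\nu^{-1}(M)=(L\setminus\ell)\times[0,\infty)$, and $\nu$ is a homeomorphism over $M$.
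* **Type II.** We have $\dim_{\mathbb R}M\ge5$, and both inclusions $\partial_\pm W\cap M\subset W\cap M$ are homotopy equivalences.

**Proposition 2.2.** *If every stratum of $N$ is of type I or II, then $N$ is engulfable.*

We use Stallings' engulfing theorem ([St]; [Ru, Theorem 4.2.1]). Let $O$ be open in a PL $p$-manifold $M$ without boundary, and let $P$ be a closed subpolyhedron of dimension $q\le p-3$ with $P\setminus O$ compact. If $(M,O)$ is $q$-connected, then $P\subset g(O)$ for the final map $g$ of a compactly supported isotopy.

*Proof.* A compactly supported isotopy $g_s$ of $M\setminus\partial N$ extends to a move of $N$ which fixes the other strata of dimension at most $\dim M$. Indeed, near the support, a neighbourhood of $M$ is the mapping cylinder of a bundle $E\to M$ of stratified links. Lift $g_s$ to a compactly supported bundle isotopy $\tilde g_s$. Then use $(e,u)\mapsto(\tilde g_{s(1-u)}(e),u)$, where $u=0$ is the end attached to $M$.

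It is enough to prove the following for each stratum $M$.

(∗) *Every neighbourhood $U$ of $\partial N$ contains a neighbourhood $U'$ with this property. If $Q=h(W)$ for a move $h$, and $Q\cap(\overline M\setminus M)\subset U'$, then a compactly supported isotopy of $M\setminus\partial N$ takes $Q\cap M$ into $U$.*

To see this, order the strata by increasing dimension and choose the neighbourhoods in reverse order. Successive applications of (∗) move $W$ into $U$. Any compact subset of $N$ lies in $W$ once $\varepsilon'$ is small enough.

*Type I.* Choose $a>0$ with $\nu(L\times[0,a])\subset U$, and $U'$ with $\nu^{-1}(U')\subset L\times[0,a)$. The compact set $\nu^{-1}(Q)$ misses $O\times[a,\infty)$ for some neighbourhood $O$ of $\ell$. Flow along $-\beta(z)\gamma(u)\partial_u$. Here $\beta\ge0$ equals $1$ off $O$ and vanishes near $\ell$, while $\gamma\ge0$ has compact support in $(0,\infty)$ and equals $1$ on a long interval $[a,a']$. This proves (∗).

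*Type II.* We may take $U'=U=\{|x|>a\}$ with $a$ close to $\varepsilon$. Put
$$M^\circ=M\setminus\partial N,\qquad p=\dim_{\mathbb R}M,\qquad O=M^\circ\cap U,\qquad O'=M^\circ\setminus Q.$$
For $a_1$ slightly greater than $a$ and $\varepsilon_1$ slightly smaller than $\varepsilon'$, set
$$C=M^\circ\cap\{|x|\ge a_1\}\subset O,\qquad C'=M^\circ\cap h(\{|x|\le\varepsilon_1\})\subset O'.$$
By the hypothesis on $Q$, the interiors of $C$ and $C'$ cover the complement of a compact subset of $M^\circ$. The pairs $(M^\circ\setminus C,O\setminus C)$ and $(M^\circ\setminus C',O'\setminus C')$ are homotopy equivalent to $(W\cap M,\partial_\pm W\cap M)$. So they are $q$-connected for all $q$.

Triangulate $M^\circ$ so that all but finitely many simplices lie in $C$ or in $C'$. Let $R$ be the finite complex generated by the others. Let $P$ be the union of the $2$-skeleton of $R$ and all simplices contained in $C$. Let $P^*$ be the complementary complex in the barycentric subdivision. Then $P^*\subset C'\cup R^*$, where $R^*$ is finite of dimension at most $p-3$.

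Apply Stallings' theorem in $M^\circ\setminus C$ and in $M^\circ\setminus C'$. We obtain compactly supported isotopies whose final maps satisfy
$$g(O)\supset C\cup P,\qquad g'(O')\supset C'\cup P^*.$$
Each simplex of the subdivision is the join of a face in $P$ and a face in $P^*$. Stretch along the join segments, damping the stretch away from $R$. This gives a compactly supported isotopy which preserves each simplex and whose final map $\theta$ satisfies $R\subset\theta g(O)\cup g'(O')$.

The simplices in $C$ or $C'$ remain covered, so $\theta g(O)\cup g'(O')=M^\circ$. Hence $(\theta g)^{-1}g'$ takes $Q\cap M^\circ$ into $O$. ∎

## 3. Families of surfaces

In this section $m=1$ and $k=0$. Let $\mathcal X$ be a normal threefold germ containing the $t$-axis $\Sigma$, and let $\mathcal B$ be a reduced divisor, possibly zero. Assume that $\mathcal X\setminus\Sigma$ and $\mathcal B\setminus\Sigma$ are smooth over the $t$-line.

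Write $X_t,B_t$ for the fibres, and $(L,\ell)$ for the link of $(X_0,B_0)$. The surface $X_0$ need not be normal. For small $t\ne0$, the fibre $X_t$ is normal, and $W$ is a compact $4$-manifold with $\partial_+W\cong L$.

**Theorem 3.1.** *Suppose that $H_*(W,\partial_+W;\mathbb Q)=0$, and that $W\cap\mathcal B$ is a union of annuli, each joining $\partial_-W$ to $\partial_+W$. If $\mathcal B=0$ and $(X_t,0)$ is a quotient singularity, suppose also that $X_0$ is normal and $H_*(W,\partial_+W;\mathbb Z)=0$.*

*Then, after a finite base change, $\mathcal X$ has a resolution which is smooth over the $t$-line and is an isomorphism over $\mathcal X\setminus\Sigma$, and on which the preimages of $\Sigma$ and $\Sigma\cup\mathcal B$ are divisors with relative normal crossings. In particular, by Ehresmann's theorem,*
$$(X_t\setminus0,\ B_t\setminus0)\cong(L,\ell)\times[0,\infty).$$

The hypotheses imply that every component of $\mathcal B$ contains $\Sigma$. They are preserved by base change. So is the normality of $\mathcal X$, by Serre's criterion.

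### 3.1. Preliminaries

We use the terminology and basic theory of pairs from [KM]; see [Fu] for the analytic setting. Projective modifications of the germ $\mathcal X$ are regarded as projective schemes over the excellent ring $\mathcal O_{\mathcal X,0}$. We need three results.

**Semistable reduction** ([KKMS]; [KM, Theorem 7.17]). After base change there is a projective resolution $\pi:\mathcal Y\to\mathcal X$, an isomorphism over $\mathcal X\setminus\Sigma$, such that $\pi^{-1}(0)$ and $\pi^{-1}(\Sigma)$ are divisors and $\mathcal D+Y_0$ is reduced with simple normal crossings. Here, and on every later model:

* $\mathcal D$ is the strict transform of $\mathcal B$ plus all exceptional divisors dominating $\Sigma$;
* $Y_0=\operatorname{div}(t)=Y'+Z$, where $Y'$ is the strict transform of $X_0$ and $Z=\sum Z_i$ consists of projective surfaces over $0$.

**The threefold minimal model program** ([BM+, Theorems G and I]). For a $\mathbb Q$-factorial dlt pair $(\mathcal Y,\Delta)$, projective and birational over $\mathcal X$, the program can be run and terminates. Each negative extremal ray has a generator $\gamma$, of integral degree on all Cartier divisors, with $-(K_{\mathcal Y}+\Delta)\cdot\gamma\le6$. By the contraction theorem in characteristic zero [KM, Fu], a line bundle of degree zero on the ray descends along its contraction.

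**The logarithmic Bogomolov–Miyaoka–Yau inequality.** If $(S,\Gamma)$ is a projective dlt surface pair, with $\Gamma$ reduced and $K_S+\Gamma$ nef, then
$$0\le(K_S+\Gamma)^2\le3e_{\rm orb}(S,\Gamma)\le3\chi(S\setminus\Gamma).\tag{1}$$
This is [Lg, Theorem 0.1], together with abundance for surfaces. Here $e_{\rm orb}(S,\Gamma)$ is the Euler characteristic of $S\setminus\Gamma$, with each point of type $\mathbb C^2/G$ counted as $1/|G|$.

The first lemma is due to Greuel and Steenbrink [GS] for smoothings.

**Lemma 3.2.** *The nearby fibre $M$ of a flat one-parameter deformation of a normal surface singularity is connected, with $H^i(M;\mathbb Q)=0$ for $i\ne0,2$. Thus $\chi(M)\ge1$, with equality exactly when $M$ is rationally acyclic.*

*Proof.* The interior of $M$ is a normal Stein surface. So $M$ has no cohomology above degree two, and $H^1_c(\mathcal O)=0$ on the interior. The exponential sequence with compact supports gives $H^i(M,\partial M)=0$ for $i\le1$. Since $\partial M$ is connected, so is $M$.

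The total space is Cohen–Macaulay of dimension three. The exponential sequence on its punctured germ therefore shows that its link $\Lambda$ has $H^1(\Lambda)=0$.

The link $\Lambda$ is the union of $\partial M\times\text{disc}$ and a mapping torus of $M$. By the Wang sequence, $H^2(\Lambda,\partial M)\to H^2(M,\partial M)$ is injective. Hence the restriction to $\partial M$ of any class in $H^1(M)$ extends to $\Lambda$, and so vanishes. Since $H^1(M,\partial M)=0$, the class itself vanishes. ∎

The next lemma replaces a $\mathbb Q$-Gorenstein hypothesis.

**Lemma 3.3.** *Assume $H_*(W,\partial_+W;R)=0$, where $R=\mathbb Z$ or $\mathbb Q$. Let $\pi:\mathcal Y\to\mathcal X$ be a normal projective modification which is an isomorphism over $\mathcal X\setminus\Sigma$.*

1. *The restriction $H^*(\mathcal X\setminus\Sigma;R)\to H^*(L;R)$ is an isomorphism.*
2. *If $\mathcal Y$ is smooth, the exceptional divisors span $H^2(\mathcal Y;\mathbb Q)$.*
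3. *The exceptional locus of $\pi$ is a union of divisors.*

*Proof.* The space $\mathcal X\setminus\Sigma$ is homotopy equivalent to the union of $L\times\text{disc}$ and a mapping torus of $W$. The Wang sequence gives (1).

The restriction to $L$ of a class in $H^2(\mathcal Y;\mathbb Q)$ extends to a resolution of $X_0$. It therefore vanishes, since the intersection matrix of that resolution is nondegenerate. By (1), the class vanishes on $\mathcal X\setminus\Sigma$. This proves (2).

For (3), take a resolution $g:\widetilde{\mathcal Y}\to\mathcal Y$ which is an isomorphism over the smooth locus, and a $\pi$-ample divisor $A$. By (2), $g^*A\equiv G$ for a $\pi g$-exceptional $\mathbb Q$-divisor $G$. By the negativity lemma [KM, 3.39], each fibre of $\pi g$ is contained in $\operatorname{Supp}G$ or is disjoint from it.

Let $y$ lie on no $\pi$-exceptional divisor. Over a neighbourhood of $y$, the divisor $G$ is $g$-exceptional and $g$-numerically trivial, hence zero. So the fibre over $\pi(y)$ misses $\operatorname{Supp}G$. Then $A$ is numerically trivial on $\pi^{-1}(\pi(y))$, which must be a point. ∎

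We also use a standard local covering.

**Lemma 3.4.** *Let $(\mathcal Y,\Delta)$ be a $\mathbb Q$-factorial dlt threefold pair with $\Delta$ reduced. Let $S_1,\dots,S_c$ be the components of $\Delta$ through $y$. Let $\mathcal Y^\sharp\to(\mathcal Y,y)$ be the abelian cover, étale over the smooth locus, associated with the subgroup they generate in the local class group.*

*Then $\mathcal Y^\sharp$ is Cohen–Macaulay, and the preimages $S_i^\sharp$ are normal Cartier divisors. If $c\ge2$, then $\mathcal Y^\sharp$ is smooth and the $S_i^\sharp$ are coordinate planes.*

*Proof.* Each $(\mathcal Y,S_i)$ is plt, so the first assertion follows from [KM, 5.20, 5.22, 5.51]. If $c=3$, then $y$ is an lc centre and the pair has simple normal crossings there.

Suppose $c=2$. Then neither $y$ nor its preimage is an lc centre. Intersections of lc centres are unions of lc centres, and minimal lc centres are normal. Hence the support of $S_1^\sharp\cap S_2^\sharp$ is a smooth curve. This intersection is generically reduced and Cohen–Macaulay, so it is reduced. A threefold in which two equations define a smooth curve is smooth, and those equations are part of a coordinate system. ∎

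### 3.2. The main case

Assume that $\mathcal B\neq0$, or that $(X_t,0)$ is not a quotient singularity.

**Step 1: a minimal model.** Start with the semistable model and run the $(K_{\mathcal Y}+\mathcal D+Y_0)$-program over $\mathcal X$. We obtain a $\mathbb Q$-factorial dlt pair, still written $(\mathcal Y,\mathcal D+Y_0)$, on which
$$P=K_{\mathcal Y}+\mathcal D$$
is nef over $\mathcal X$. We claim that
$$\pi^{-1}(\Sigma)\subset\mathcal D\cup Z.\tag{2}$$
For fibres of positive dimension this is Lemma 3.3(3). If $\pi$ is an isomorphism over a point of $\Sigma$, then $(X_t,0)$ is klt for small $t\ne0$, hence a quotient singularity. In that case $\mathcal B\ne0$ and $\Sigma\subset\mathcal B$. This proves (2).

Consequently, for $t\ne0$ the surface $Y_t\setminus\mathcal D=X_t\setminus(B_t\cup0)$ is smooth. Its Euler characteristic is $\chi(W)-\chi(W\cap\mathcal B)=0$.

For $y\in\pi^{-1}(0)$, let $M_y$ be the Milnor fibre of $t$ at $y$, and put $e(y)=\chi(M_y\setminus\mathcal D)$. Nearby cycles commute with proper direct images, so
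$$\int_{\pi^{-1}(0)}e\,d\chi=0.\tag{3}$$

**Step 2: the compact components have volume zero.** Suppose $y$ lies on $c\ge2$ components of $\mathcal D+Y_0$. On the cover of Lemma 3.4, the function $t$ is a unit times a product of distinct coordinates. Thus $M_y\setminus\mathcal D$ has a finite unramified cover homotopy equivalent to $(S^1)^{c-1}$, and $e(y)=0$.

By (2), every other point of $\pi^{-1}(0)$ lies in some $Z_i^\circ=Z_i\setminus\Gamma_i$. Here $\Gamma_i$ is the reduced curve cut on $Z_i$ by the other components of $\mathcal D+Y_0$. The surface $Z_i$ is normal. At its smooth points in $Z_i^\circ$ we have $e=1$, and at the finitely many others $e\ge1$ by Lemma 3.2.

Along $Z_i^\circ$ the divisor $Z_i$ is Cartier, so adjunction gives $P|_{Z_i}=K_{Z_i}+\Gamma_i$, with no fractional terms. Now (1) and (3) give
$$0\ \ge\ \sum_i\chi(Z_i^\circ)\ \ge\ \frac13\sum_iP^2\cdot Z_i .$$
Since $P$ is nef, we conclude that
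$$P^2\cdot Z_i=0\quad\text{for every }i.\tag{4}$$

**Step 3: contracting $Z$.** Choose $r$ with $rP$ Cartier, and a rational $\alpha>0$ with $\alpha<1/(6r+1)$. Run the $(P+\alpha Z)$-program over $\mathcal X$.

Since $P$ is nef, a negative extremal ray is negative for both $Z$ and $P+Z$. The pair $(\mathcal Y,\mathcal D+Z)$ is dlt, so we may choose its generator $\gamma$ with $(P+Z)\cdot\gamma\ge-6$. Then
$$0\le(1-\alpha)P\cdot\gamma<-\alpha(P+Z)\cdot\gamma\le6\alpha.$$
As $rP\cdot\gamma$ is an integer, $P\cdot\gamma=0$.

After this step, therefore, $rP$ is still Cartier and nef, and $(\mathcal Y,\mathcal D+Z)$ is still dlt. The argument applies again at each step. Every step is an isomorphism over $t\ne0$ and is crepant for $K_{\mathcal Y}+\mathcal D+Y_0$. So $(\mathcal Y,\mathcal D+Y_0)$ remains lc, and (4) is preserved by the projection formula.

At the end, both $P$ and $P+\alpha Z$ are nef. Suppose $Z\neq0$. Since $Y_0$ is connected, the pull-back $C$ of $Z$ to a resolution of $Y'$ is a nonzero effective exceptional $\mathbb Q$-divisor. Hence $C^2<0$ and $P\cdot C\ge0$. Using $Z+Y'\sim0$ and (4), we get
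$$0\le P\cdot(P+\alpha Z)\cdot Z=-\alpha\,P\cdot C.$$
Thus $P\cdot C=0$. But then $0\le(P+\alpha Z)\cdot C=\alpha C^2<0$, a contradiction. So $Z=0$.

**Step 4: local triviality.** On the final model, $(\mathcal Y,\mathcal D)$ is dlt and $(\mathcal Y,\mathcal D+Y_0)$ is lc. Statements (2) and (3) still hold, with the same proofs. Let $y\in\pi^{-1}(0)$. It lies on $c\ge1$ components of $\mathcal D$. Take the cover of Lemma 3.4 for $(\mathcal Y,\mathcal D)$.

If $c\ge2$, the components of $\mathcal D^\sharp$ are coordinate planes $x_i=0$. Log canonicity and adjunction force $c=2$, with $t$ of order one on the curve $x_1=x_2=0$. So $(x_1,x_2,t)$ are coordinates, and $e(y)=0$.

If $c=1$, write $\mathcal D^\sharp=\{x_1=0\}$ and $\Gamma=\{x_1=t=0\}$. By adjunction $(\mathcal D^\sharp,\Gamma)$ is lc, so $\Gamma$ is a reduced curve.

The central fibre of $\mathcal Y^\sharp$ is Cohen–Macaulay. It is smooth off $\Gamma$ by (2), and smooth at every smooth point of its Cartier divisor $\Gamma$. Hence it is normal. Since $\mathcal D^\sharp$ is normal, it is a smoothing of $\Gamma$.

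Let $M^\sharp$ be the nearby fibre of $\mathcal Y^\sharp$, and let $q$ be the degree of the cover. Lemma 3.2 gives
$$q\,e(y)=\chi(M^\sharp)-\chi(M^\sharp\cap\mathcal D^\sharp)\ \ge\ 1-(1-\mu(\Gamma))=\mu(\Gamma).$$
The Milnor number $\mu(\Gamma)$ is positive unless $\Gamma$ is smooth [BG]. If $\Gamma$ is smooth, then $x_1,t$ extend to coordinates $(x_1,x_2,t)$, and $e(y)=0$. The same cover shows that $e=0$ on a punctured neighbourhood of $y$ in $\pi^{-1}(0)$, whether or not $\Gamma$ is smooth.

Thus $e$ is nonnegative with finite support. By (3) it vanishes, so every such $\Gamma$ is smooth. We may choose $x_1,x_2$ semi-invariant under the abelian covering group $G$. Then, near each $y$,
$$(\mathcal Y,\mathcal D)\cong\big((\mathbb C^2,\text{one or two axes})/G\big)\times(t\text{-disc}).$$

The set $\pi^{-1}(\Sigma)$ is compatible with these products. If $\pi$ is not an isomorphism, this set is a union of components of $\mathcal D$, by Lemma 3.3(3). If $\pi$ is an isomorphism, $\Sigma$ is either the singular locus of the pair, or a section inside a smooth pair, which we straighten by changing $x_2$.

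The minimal good resolutions of these local products glue. After blowing up the section if necessary, we obtain the required resolution. ∎

### 3.3. The quotient case

Now $\mathcal B=0$, the germ $(X_t,0)$ is a quotient singularity, and $X_0$ is normal. We show that the family is analytically trivial after base change.

Let $\pi:\mathcal Y\to\mathcal X$ be the semistable model, so that $Z=\pi^{-1}(0)$. Put $C=Y'\cap Z$.

**Step 1: a specialization formula.** For a line bundle $A$ on a resolution $(Y,E)$ of a normal surface germ, set
$$c(A)=\dim\frac{H^0(Y\setminus E,A)}{H^0(Y,A)}+h^1(Y,A)\ \ge0.$$
For a line bundle $\mathcal A$ on $\mathcal Y$, put $\mathcal M=(\pi_*\mathcal A)^{**}$. Let $\lambda(\mathcal A)$ be the colength of $\mathcal M/t\mathcal M$ in its reflexive hull on $X_0$. We claim that, for small $t\neq0$,
$$c(\mathcal A|_{Y'})-c(\mathcal A|_{Y_t})=\lambda(\mathcal A)+\chi\big(Z,\mathcal A|_Z(-C)\big).\tag{5}$$

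Write $R^j=R^j\pi_*\mathcal A$. The modules $\mathcal M/R^0$, $R^1$ and $R^2$ are finite over $\mathbb C\{t\}$. The last has rank zero, and the ranks of the first two add up to $c(\mathcal A|_{Y_t})$. For any finite $\mathbb C\{t\}$-module, the rank equals $\dim\operatorname{coker}t-\dim\ker t$. Moreover, there are exact sequences
$$0\to R^j/tR^j\to H^j(Y_0,\mathcal A)\to\ker(t\mid R^{j+1})\to0.$$
Let $\rho:H^0(Y_0,\mathcal A)\to H^0(X_0\setminus0,\mathcal A)$ be the restriction. Counting dimensions gives
$$\dim\operatorname{coker}\rho-\dim\ker\rho+h^1(Y_0,\mathcal A)-h^2(Y_0,\mathcal A)=\lambda(\mathcal A)+c(\mathcal A|_{Y_t}).$$
Evaluating the left side with $0\to\mathcal A|_Z(-C)\to\mathcal A|_{Y_0}\to\mathcal A|_{Y'}\to0$ proves (5).

**Step 2: $X_0$ is rational.** This step uses only the rational homology hypothesis. By duality, $W$ is a rational homology cobordism, so $b_1(L)=b_1(\partial_-W)=0$. Hence $C$ is a tree of rational curves and $\chi(\mathcal O_C)=1$.

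The space $\mathcal Y$ retracts onto $Z$. By Lemma 3.3, $H^1(Z;\mathbb Q)=0$, and $H^2(Z;\mathbb Q)$ is spanned by Chern classes of line bundles.

For the projective normal crossing surface $Z$, the maps $H^j(Z;\mathbb C)\to H^j(Z,\mathcal O_Z)$ are onto. Chern classes map to zero, so $\chi(\mathcal O_Z)=1$. Formula (5) with $\mathcal A=\mathcal O$ now gives $p_g(X_0)=p_g(X_t,0)=0$.

**Step 3: the index.** By Elkik's theorem [El], $\mathcal X$ has rational singularities. So $\operatorname{Pic}\mathcal Y$ injects into $H^2(\mathcal Y;\mathbb Z)$. Dividing by the exceptional divisors, and using the integral hypothesis, we obtain
$$\operatorname{Cl}(\mathcal X)\hookrightarrow H^2(\mathcal X\setminus\Sigma;\mathbb Z)\cong H^2(\partial_-W;\mathbb Z)=\operatorname{Cl}(X_t,0).$$
Therefore $K_{\mathcal X}$ has finite index $r$, equal to the index of $(X_t,0)$.

**Step 4: the sheaves $\omega_{\mathcal X}^{[j]}$ restrict to reflexive sheaves on $X_0$.** Consider a good resolution $Y$ of a rational singularity, with its $\mathbb Q$-valued intersection form. Put
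$$\delta(A)=c(A)+\tfrac12A\cdot(A-K_Y).$$
By Riemann–Roch on the exceptional curves, $\delta(A)$ is unchanged by twisting with an exceptional divisor.

Each class modulo such twists contains a bundle with $c=0$. This is the pull-back, modulo torsion, of the corresponding reflexive sheaf [Es]. Hence $\delta(A)$ is the maximum of $\frac12A'\cdot(A'-K_Y)$ over the class of $A$. Also $\delta(\mathcal O)=0$.

Let $\mathfrak s_A$ be the canonical spin$^c$ structure of the link, twisted by $A$. By Némethi [Ne, §8], its Ozsváth–Szabó correction term is
$$d(\mathfrak s_A)=\max_{A'}\frac{(2A'-K_Y)^2+b_2(Y)}4,$$
where the maximum is over the same class. Therefore
$$2\delta(A)=d(\mathfrak s_A)-d(\mathfrak s_{\mathcal O}).$$

Correction terms are invariant under spin$^c$ rational homology cobordism [OS]. For $\mathcal A=\omega_{\mathcal Y}^{\otimes j}$, both spin$^c$ structures extend over $W$. So $\delta(\mathcal A|_{Y'})=\delta(\mathcal A|_{Y_t})$.

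Substituting in (5) shows that $\lambda(\omega_{\mathcal Y}^{\otimes j})$ is a polynomial in $j$. It vanishes whenever $r$ divides $j$, so it vanishes identically.

**Step 5: the canonical cover.** Let $\mathcal X^\sharp\to\mathcal X$ be the index one cover. By Step 4, its central fibre is normal, and hence Gorenstein. By Step 3, there is a single point over $(0,t)$, at which $X_t^\sharp$ is Du Val or smooth.

We have $\chi(X_t^\sharp)=1+r\chi(W)=1$. By Lemma 3.2, $X_t^\sharp$ is rationally acyclic. By excision and duality, the rational homology hypothesis holds for $\mathcal X^\sharp$. Step 2 then shows that $X_0^\sharp$ is rational, so it is Du Val or smooth.

Finally, $\mu(X_0^\sharp)-\mu(X_t^\sharp)=\chi(X_t^\sharp)-1=0$. A μ-constant deformation of a simple singularity is analytically trivial. Thus $\partial_t$ lifts to a holomorphic vector field on $\mathcal X^\sharp$ tangent to the section. Its average over the covering group trivializes $(\mathcal X,\Sigma)$. This completes the proof of Theorem 3.1. ∎

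## 4. Proof of Theorem A

By Whitney's condition (a), the union of the conormal bundles of the strata is closed. So the critical locus of the family is analytic and finite over the parameter space. Conservation and positivity of intersection numbers give (1)⇔(2).

An isolated critical point on a stratum has positive Milnor number, so the function is not topologically a submersion there. This gives (3)⇒(1).

Assume (1). Apply Section 2 to $\mathcal X=X\times\mathbb C^m$ and $F(x,t)=f_t(x)$. By Proposition 2.1, it suffices to show that $N_t$ is engulfable for all small $t$. For $t=0$ this follows from the conic structure.

We may assume $m=1$. Indeed, by Hardt's triviality theorem the set of $t$ for which $N_t$ is not engulfable is subanalytic. If it accumulated at $0$, we could select a real analytic arc in it and complexify the arc.

We may also assume that the strata are connected as germs. Fix a small $t\ne0$, and write $W_S=W\cap S$ and $\partial_\pm W_S=\partial_\pm W\cap S$.

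We use the local Lefschetz theorem of Hamm and Lê ([HL]; see also [GM, Part II, §1.3]).

**(L)** *If $f$ has an isolated critical point and $S$ is a stratum of dimension $d$, then for a small sphere $\mathbb S$ the pair $(S\cap\mathbb S,\ S\cap\mathbb S\cap f^{-1}(0))$ is $(d-2)$-connected.*

This is often stated with a thin neighbourhood $\{|f|\le\delta\}$ in place of $f^{-1}(0)$. Here the two versions agree, by transversality and Thom's isotopy lemma.

**Lemma 4.1.** *For every stratum $S\ne\{0\}$ and every local system $\mathcal L$ on $S\cap\{|x|\le\varepsilon\}$,*
$$H_*(W_S,\partial_-W_S;\mathcal L)=H_*(W_S,\partial_+W_S;\mathcal L)=0.$$
*If $\dim S\ge4$, both inclusions $\partial_\pm W_S\subset W_S$ are homotopy equivalences.*

*Proof.* For $\eta'\ll\varepsilon'$, put
$$O=X\cap\{|x|\le\varepsilon'\},\qquad O'=O\cap\{|f_t|\le\eta'\},\qquad T'=T_t\cap\{|f_t|\le\eta'\}.$$
In this proof, an equivalence means a stratum-preserving homotopy equivalence.

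The inclusion of a Milnor tube in its Milnor ball is an equivalence. Hence $O'\subset O$ and $O\subset T_0$ are equivalences. Thom's isotopy lemma gives a stratified homeomorphism $T_0\cong T_t$ which is the identity near $0$. So $O\subset T_t$ is an equivalence. By (1), $f_t$ fibres $T_t$ over the punctured disc, so $T'\subset T_t$ is an equivalence too.

It follows that $O'\subset T'$ is an equivalence. Both spaces are compact, so on each stratum it restricts to a proper homotopy equivalence. On the other hand,
$$T'=O'\cup_{\partial_-W\times\text{disc}}(W\times\text{disc}).\tag{6}$$
By excision, both $H_*(W_S,\partial_-W_S;\mathcal L)$ and $H^*_c(W_S,\partial_-W_S;\mathcal L)$ vanish. Poincaré–Lefschetz duality gives the assertion for $\partial_+$.

Let $\dim S\ge4$, and let $G=\pi_1(S\cap\{|x|\le\varepsilon\})$. The set $\partial_+W_S$ is isotopic in $S$ to the part in $S$ of the link of $f_0^{-1}(0)$. Applying (L) to $f_t$ and $f_0$, we see that both $\partial_\pm W_S$ are connected and that their fundamental groups map isomorphically to $G$.

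The space $W_S$ is connected, by the vanishing in degree zero. Van Kampen's theorem applied to (6) shows that $\pi_1(W_S)\to G$ is an isomorphism. Take $\mathcal L=\mathbb Z[G]$ and apply Whitehead's theorem. ∎

We now verify the hypothesis of Proposition 2.2 for $M=S\cap N_t$.

* If $\dim S=1$, then $W_S$ is a finite set with empty boundary. Lemma 4.1 shows that $M$ is empty.
* If $\dim S=2$, then $W_S$ is a compact oriented surface, since $N_t$ has no smaller strata. By Lemma 4.1 it is a union of annuli joining the two ends. So $M$ is of type I.
* If $\dim S\ge4$, then $M$ has real dimension at least six and is of type II.

It remains to treat $\dim S=3$. Let $X'\to\overline S$ be the normalization. Let $B'\subset X'$ be the reduced preimage of the closures of the two-dimensional strata in $\overline S$.

*Over a two-dimensional stratum $S'$, the space $X'$ is smooth and $B'\to S'$ is étale.* This is classical, and we recall the argument. Write $S'=\mathbb C^2\times0$ in local coordinates $(z,v)$. By Hironaka's normal pseudo-flatness theorem [Hi], the directions of $v$ for $(z,v)\in S$ have finitely many limits at a given point of $S'$. Choose a linear form $l$ vanishing on none of them.

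The map $(z,v)\mapsto(z,l(v))$ is then finite on $\overline S$, and the preimage of $\mathbb C^2\times0$ is $S'$. By Whitney's conditions, each limit of tangent spaces of $S$ is spanned by $\mathbb C^2\times0$ and one of these directions. So the map is étale on $S$. Each branch of the normalization is therefore a standard cover $(z,u)\mapsto(z,u^e)$, as claimed.

*The associated family of surfaces.* Let $\mathcal X_1=\{F=0\}\subset X'\times\mathbb C$. Away from $\Sigma$ it avoids the preimages of the one-dimensional strata. Hence $\mathcal X_1$ and its intersection with $B'\times\mathbb C$ are smooth over the $t$-line away from $\Sigma$.

By (L), each fibre of $\mathcal X_1$ is irreducible at $0$. So $\mathcal X_1$ is locally irreducible along $\Sigma$, and its normalization $\mathcal X_2\to\mathcal X_1$ is a homeomorphism. In particular, $\Sigma$ lifts to a section. Let $\mathcal B\subset\mathcal X_2$ be the reduced preimage of $B'$.

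The pair $(\mathcal X_2,\mathcal B)$ is a family as in Section 3. Its cobordism $\widetilde W$ may be taken to be the preimage of $W\cap\overline S$. The surface $\widetilde W\cap\mathcal B$ is an unramified cover of the annuli found above, and $\widetilde W\setminus\mathcal B=W_S$. Lemma 4.1 and the Gysin sequence give
$$H_*(\widetilde W,\partial_+\widetilde W;\mathbb Z)=0.$$

*Normality in the quotient case.* Suppose that the normalization of $V=\{f_t=0\}\subset(X',0)$ is a quotient singularity. We must check that the central fibre of $\mathcal X_2$ is normal.

Take a resolution $\widetilde X\to X'$ on which the strict transform $\widetilde V$ is smooth. By Grauert–Riemenschneider vanishing, the residue map
$$H^0(\omega_{\widetilde X}(\widetilde V))\to H^0(\omega_{\widetilde V})$$
is onto. Quotient singularities are rational, so the target equals $H^0(V\setminus0,\omega_V)$. Hence the injection
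$$\omega_{X'}/f_t\,\omega_{X'}\to H^0(V\setminus0,\omega_V)$$
is bijective.

Thus $\omega_{X'}$ has depth three. By duality, $\mathcal O_{X'}=\operatorname{Hom}(\omega_{X'},\omega_{X'})$ is Cohen–Macaulay. The surface $\{f_0=0\}\subset X'$ is then Cohen–Macaulay with an isolated singularity, so it is normal. Consequently $\mathcal X_2=\mathcal X_1$ has normal central fibre.

All the hypotheses of Theorem 3.1 now hold. The product structure it provides, composed with the finite map to $\overline M$, shows that $M$ is of type I. Propositions 2.2 and 2.1 complete the proof. ∎

## 5. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* The total space $\mathcal X$ is normal. By excision and duality, $X_t$ is acyclic over $R=\mathbb Z$ or $\mathbb Q$ exactly when $H_*(W,\partial_\pm W;R)=0$. So Theorem 3.1 gives (1)⇒(2).

If $(X_t,0)$ is not a quotient singularity, Lemma 3.2 and Theorem 3.1 give (2) from $\chi(X_t)=1$ alone.

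Ehresmann's theorem gives (2)⇒(1). The implication (3)⇒(1) holds because the cohomology of the nearby fibre is a topological invariant of the germ $t:\mathcal X\to\mathbb C$.

Finally, assume (1) and (2). The case $n=2$ is trivial. If $n=3$, we have a μ-constant family of hypersurfaces, and Theorem A applies.

If $n\ge4$, apply Section 2 with $k=0$ to $\mathbb C^n\times\mathbb C$, stratified off $\Sigma$ by $\mathcal X$ and its complement. The stratum $X_t\setminus0$ is of type I, by (2).

Since $W$ has real codimension at least four in the shell $\{\varepsilon'\le|x|\le\varepsilon\}$, its complement and both ends of that complement are simply connected. The Gysin sequence shows that the inclusions of both ends are homology equivalences. The open stratum is therefore of type II. Propositions 2.2 and 2.1 give (3). ∎

*Proof of Corollary C.* A two-dimensional ICIS is normal. A nearby fibre $X_t$ is homotopy equivalent to a bouquet of $\mu(X_0,0)-\sum_x\mu(X_t,x)$ two-spheres [Lo]. If $\mu(X_t,0)$ is constant, then $X_t$ is contractible and has no other singular point. Apply Theorem B. ∎
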